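# Lyapunov instability of degenerate closed geodesics, and the index of a stable analytic fixed point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hu, Portaluri and Yang proved that a parity condition on the spectral index makes a closed semi-Riemannian geodesic linearly unstable. For a degenerate geodesic this does not imply instability of the geodesic flow. We prove a nonlinear criterion, valid in every dimension and signature, for isolated closed geodesics of analytic metrics and for smooth ones of finite type. In particular, an isolated minimizing closed geodesic on an orientable even-dimensional analytic Riemannian manifold is Lyapunov unstable. The main step is that a Lyapunov stable isolated fixed point of an analytic diffeomorphism has index 1, in every dimension. This also extends Brunella's theorem from dimension three to all odd dimensions, and proves the analytic case of the Kozlov–Treshchev instability conjecture.

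## 1. Introduction

### 1.1. Known results

Let $(M,g)$ be a smooth semi-Riemannian manifold of dimension $n+1\ge2$. Let $\gamma:[0,T]\to M$ be a closed geodesic with $g(\dot\gamma,\dot\gamma)=e=\pm1$, and choose a parallel orthonormal normal frame $\nu_1,\dots,\nu_n$. In this frame the metric is a diagonal matrix $G$ with entries $\pm1$. The holonomy $A$, defined by $\sum u_i\nu_i(T)=\sum(Au)_i\nu_i(0)$, satisfies $A^{\mathsf T}GA=G$. The Jacobi operator
$$\mathcal A=-G\frac{d^2}{dt^2}+R(t)$$
is self-adjoint in $L^2([0,T],\mathbb R^n)$ on the domain
$$\mathcal W=\{u\in W^{2,2}: u(0)=Au(T),\ \dot u(0)=A\dot u(T)\}.$$

The *spectral index* $\iota(\gamma)$ of [HPY] is the spectral flow of $\mathcal A+sG$, $0\le s\le s_0$, for large $s_0$. A zero eigenvalue is counted as positive. In the Riemannian case $\iota(\gamma)$ is the Morse index. Put
$$\sigma(\gamma)=(-1)^{\iota(\gamma)+n}\det A .$$
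The alternative hypotheses (OR) and (NOR) of [HPY] say exactly that $\sigma(\gamma)=-1$.

**Theorem (Hu–Portaluri–Yang [HPY]).** *If $\sigma(\gamma)=-1$, then $\gamma$ is linearly unstable: its linearized Poincaré map is not semisimple or has an eigenvalue off the unit circle.*

This extends results of Poincaré, of Treshchev (see [BT]), and of Hu and Sun [HS]. It was later extended to general Lagrangian systems [PWY1, PWY2], and quantitative spectral bounds are known for reversible systems [PW]. These results concern the linearized map. When $\gamma$ is degenerate, the instability they detect may be only a Jordan block, and $\gamma$ may still be Lyapunov stable (Example 7.1).

A conference abstract [De] announces instability of isolated minimizers in even dimension by means of the Conley–Zehnder index. That index also depends only on the linearized flow.

The best nonlinear results I know of are the following.

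- A Lyapunov stable isolated fixed point of an orientation-preserving planar homeomorphism has index 1 (Dancer–Ortega [DO]). In dimension at least 3 this fails, even for $C^\infty$ flows (Bonatti–Villadelprat [BV]).
- Minimizing closed orbits on orientable surfaces are orbitally unstable. In higher dimension this is known under symmetry assumptions (Ureña [U]).
- An analytic vector field on $\mathbb R^3$ with an isolated zero has a nonconstant trajectory tending to that zero in the past or in the future (Brunella [Br]).
- Kozlov and Treshchev [KT1] discuss the conjecture that an isolated equilibrium of a measure-preserving system in odd dimension is unstable. They prove it when there is a quasihomogeneous truncation with an isolated zero, and give a flat $C^\infty$ counterexample. See also [KT2].

### 1.2. New results

Let $F$ be a germ of a $C^\infty$ diffeomorphism of $(\mathbb R^d,0)$. We say that $F$ has *finite type* if, for some $c>0$ and some integer $k\ge1$,
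$$|x-F(x)|\ge c|x|^k\quad\text{near }0. \tag{1}$$
This property is preserved by smooth conjugation and by inversion. By Łojasiewicz's inequality, it holds whenever $F$ is real analytic and $0$ is an isolated fixed point.

The *index* $i(F)$ is the local Brouwer degree of $\mathrm{id}-F$ at $0$. An *outgoing orbit* is a sequence of nonzero points $x_j\to0$ with $F(x_{j+1})=x_j$. Its existence implies that $0$ is Lyapunov unstable.

We call $\gamma$ isolated, of finite type, or Lyapunov stable if the fixed point of its Poincaré map $F$ is so. Outgoing orbits of $F$ and $F^{-1}$ give geodesics, different from $\gamma$, that are asymptotic to $\gamma$ in the past and in the future respectively. For lightlike $\gamma$ we use the Poincaré map on the bundle of null rays.

For an isolated non-lightlike $\gamma$, Lyapunov–Schmidt reduction of the signed length functional gives a function $\psi$ on $\ker\mathcal A$ with an isolated critical point at $0$ (see §6). Put
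$$\delta(\gamma)=\deg(\nabla\psi,0),$$
with $\delta(\gamma)=1$ if $\ker\mathcal A=0$.

**Theorem A.** *Let $\gamma$ be a closed geodesic of finite type, for example an isolated closed geodesic of an analytic metric.*

1. *Suppose $\gamma$ is not lightlike and $\sigma(\gamma)\delta(\gamma)\ne1$. Then $\gamma$ is Lyapunov unstable, and it has both a past-asymptotic and a future-asymptotic geodesic. In particular, this holds under (OR) or (NOR) unless $\delta(\gamma)=-1$.*
2. *If $\gamma$ is lightlike, then it has a past-asymptotic or a future-asymptotic lightlike geodesic.*

There is no restriction on the nullity, the Jordan blocks or the resonances. Part 1 also applies when $\sigma=1$ and $\delta\neq1$. That case and the lightlike case lie outside the criterion of [HPY].

**Corollary B.** *Let $\gamma$ be a Riemannian closed geodesic of finite type that locally minimizes length. Suppose that $\dim M$ is even and $\gamma$ preserves orientation, or that $\dim M$ is odd and $\gamma$ reverses orientation. Then $\gamma$ is Lyapunov unstable. The same holds for timelike Lorentzian closed geodesics that locally maximize length.*

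Section 7 shows that neither the exception $\delta=-1$ in Theorem A nor the finite type hypothesis in Corollary B can be deleted.

Both results come from a general theorem.

**Theorem C.** *If $F$ has finite type and $i(F)\ne1$, then $F$ has an outgoing orbit. In particular, a Lyapunov stable isolated fixed point of an analytic diffeomorphism has index 1.*

**Corollary D.** *Let $X$ be an analytic vector field with an isolated zero at $0\in\mathbb R^d$. More generally, let $X$ be smooth with $X(0)=0$ and $|X(x)|\ge c|x|^k$.*

1. *If $\operatorname{ind}X\ne1$, a nonconstant trajectory tends to $0$ as $t\to+\infty$. If $\operatorname{ind}X\ne(-1)^d$, one tends to $0$ as $t\to-\infty$. For odd $d$, at least one of the two therefore exists.*
2. *If $d$ is odd and $X$ preserves a measure with positive continuous density, then $0$ is Lyapunov unstable.*

### 1.3. Method

A homogeneous vector field of index different from 1 has an incoming invariant ray, by a classical degree argument that compares it with the Euler field (cf. [KT1]). The new idea here is to compare instead with vectors along which any prescribed finite set of polynomials satisfies $\dot a=a\log|a|+O(|a|)$. By logical compactness, this produces a solution in an ordered differential field. Theorems of Aschenbrenner, van den Dries and van der Hoeven turn it into a real non-oscillating trajectory (§3).

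We apply this to a polynomial approximation of $F$ and then shadow the trajectory by a true orbit (§§4–5). The passage from approximate to true asymptotic solutions is a classical strategy; see [LS] for formal invariant curves. We also use Takens's idea of formally embedding a map in a flow, and Perron's unitary triangularization.

## 2. Tools from asymptotic differential algebra

An *ordered valued field* is an ordered field with a convex subring $\mathcal O\ni1$. Write $f\preccurlyeq h$ if $f\in h\mathcal O$. Write $f\prec h$ if $h\neq0$ and $f/h$ lies in the maximal ideal of $\mathcal O$.

A *pre-$H$-field* [ADH1, §10.5] is an ordered valued field with a derivation such that:

- **(H1)** if $f\preccurlyeq1$ and $0\ne h\prec1$, then $f'\prec h'/h$;
- **(H2)** if $f>\mathcal O$, then $f'>0$.

The derivation is *small* if $f\prec1$ implies $f'\prec1$.

A *Hardy field* is a field of germs at $+\infty$ of real differentiable functions that is closed under differentiation. Each of its elements has eventually constant sign and is eventually monotone. Here $\mathcal O$ consists of the bounded germs, so $f\prec1$ means $f(t)\to0$.

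The *$H$-closed fields* are the Liouville closed, $\omega$-free, newtonian $H$-fields of [ADH1]. They are pre-$H$-fields in which $\mathcal O$ is the convex hull of the constants. We need only the following facts.

**(F1)** Every pre-$H$-field embeds, as an ordered valued differential field, in an $H$-closed field [ADH1, §§10.5, 14.5].

**(F2)** The theory of $H$-closed fields with small derivation is complete, and the field $\mathbb T$ of transseries is a model. This theory eliminates quantifiers after one adds inversion and two definable predicates $\Lambda,\Omega$ to the language of ordered valued differential rings [ADH1, 15.0.2, 16.0.1, 16.6.3]. In $\mathbb T$, put $\ell_0=t$ and $\ell_{j+1}=\log\ell_j$. Then [ADH2, §2]
$$\Lambda(f)\iff\exists r:\ f<\sum_{j=0}^r\frac1{\ell_0\cdots\ell_j},\qquad \Omega(f)\iff\exists r:\ f<\sum_{j=0}^r\frac1{(\ell_0\cdots\ell_j)^2}.$$

**(F3)** There is a real closed Hardy field $\mathbf H\supset\mathbb R(t)$ that is $H$-closed with small derivation. Every monic linear differential operator over $\mathbf H[\mathrm i]$ is a product of monic first-order operators. Any maximal Hardy field has these properties [ADH3, Introduction and Corollary 9]. An earlier construction of an $H$-closed Hardy field is in [vdH].

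Fix such a field $\mathbf H$.

**Lemma 2.1.** *Let $\widehat K$ be $H$-closed with small derivation, and suppose its constant field contains $\mathbb R$. Then a first-order statement with real parameters holds in $\widehat K$ if and only if it holds in $\mathbf H$.*

*Proof.* For a constant $c\in\mathbb T$, each of $\Lambda(c)$ and $\Omega(c)$ is equivalent to $c\le0$. By completeness, the same holds in $\widehat K$ and in $\mathbf H$.

By (F2) we may assume that the statement is quantifier-free. Its terms take the same real values in both fields. The relations $=,\le,\preccurlyeq,\Lambda,\Omega$ also agree on real numbers in both fields. ∎

## 3. Non-oscillating trajectories of polynomial vector fields

**Proposition 3.1.** *Let $X$ be a polynomial vector field on $\mathbb R^m$, $m\ge1$, with an isolated zero at $0$ and $\operatorname{ind}X\ne1$. Then there is $y\in\mathbf H^m\setminus\{0\}$ with $y'=X(y)$ and $y(t)\to0$.*

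Put $\rho(x)=|x|^2$ and $0\log0=0$. Let $S\subset\mathbb R[x_1,\dots,x_m]$ be a finite set containing $x_1,\dots,x_m$ and $\rho$.

**Lemma 3.2.** *There is a constant $C$ such that, for every $|x|\le1$, the set*
$$\mathcal C(x)=\Big\{v\in\mathbb R^m:\ \big|\,da(x)v-a(x)\log|a(x)|\,\big|\le C|a(x)|\ \text{ for all }a\in S\Big\}$$
*is nonempty.*

*Proof.* The zero polynomial imposes no condition, so we discard it. Apply Hironaka's resolution of singularities, in the form of [BM, Corollary 4.9], to the product of the members of $S$. This gives a real analytic manifold $Y$ and a proper surjective analytic map $\pi:Y\to\mathbb R^m$ such that the pullback of the product is locally a monomial times a unit.

The same is then true of each factor. So near each point of $Y$ there are coordinates $u$ in which, for all $a\in S$,
$$a\circ\pi=w_a(u)\,u^{\alpha(a)},\qquad w_a\text{ nowhere zero}.$$
In this chart consider the continuous vector field $V=\sum_i u_i\log|u_i|\,\partial_{u_i}$. Off the coordinate hyperplanes,
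$$V(a\circ\pi)=(a\circ\pi)\Big(\log|a\circ\pi|-\log|w_a|+\frac{Vw_a}{w_a}\Big).$$
The last two terms in the bracket are bounded on a smaller, relatively compact chart. Hence $d\pi(V(u))\in\mathcal C(\pi(u))$ for a suitable $C$. By continuity this also holds on the coordinate hyperplanes. Finitely many such charts cover the preimage of the closed unit ball, and $\pi$ is surjective. ∎

**Lemma 3.3.** *For every small $r>0$ there are $x$ with $|x|=r$ and $\mu>0$ such that $\mu X(x)\in\mathcal C(x)$.*

*Proof.* The sets $\mathcal C(x)$ are nonempty and convex. Their graph over the sphere $|x|=r$ is closed, and it is bounded because $S$ contains the coordinates. Since $\rho\in S$, for small $r$ we have
$$2\langle x,v\rangle\le r^2(\log r^2+C)<0\qquad\text{for }v\in\mathcal C(x). \tag{2}$$

Suppose the assertion fails on this sphere. Since $X(x)\ne0$ and $0\notin\mathcal C(x)$, the compact convex hull of $\{X(x)\}\cup(-\mathcal C(x))$ does not contain $0$. So for each $x$ there is a vector $u$ with
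$$\langle u,X(x)\rangle>0,\qquad\langle u,v\rangle<0\ \text{ for all }v\in\mathcal C(x). \tag{3}$$
By compactness of the graph, the same $u$ works at nearby points. Condition (3) is convex in $u$, so a partition of unity gives a continuous field $u(x)$ on the sphere satisfying (3).

By the first inequality in (3), $u$ and $X$ have the same degree. By (2) and the second inequality, $u(x)$ is never a nonpositive multiple of $x$. So $u$ has degree 1, contradicting $\operatorname{ind}X\neq1$. ∎

*Proof of Proposition 3.1.* Write $Xa=da\cdot X$. Use the language of ordered valued fields, with constant symbols for the real numbers and for $y=(y_1,\dots,y_m)$. For a formal fraction $f=a(y)/b(y)$, let $f'$ abbreviate
$$\frac{(b\,Xa-a\,Xb)(y)}{b(y)^2}.$$
Consider the following first-order axioms, where $a,b,\tilde a,\tilde b$ range over real polynomials.

- (i) The structure is an ordered valued field extending $\mathbb R$, with $\mathbb R\subset\mathcal O$ and $0\ne\rho(y)\prec1$.
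- (ii) If $a(y)=0$, then $(Xa)(y)=0$.
- (iii) If $a,b,\tilde a,\tilde b$ are nonzero at $y$, then (H1) and (H2) hold for $f=a(y)/b(y)$ and $h=\tilde a(y)/\tilde b(y)$.

*Every finite set of these axioms has a model.* Let $S$ contain the coordinates, $\rho$, and all polynomials $a,b,\tilde a,\tilde b$ that occur in the finite set. Lemma 3.3 gives nonzero points $x^{(j)}\to0$ and numbers $\mu_j>0$ with $\mu_jX(x^{(j)})\in\mathcal C(x^{(j)})$. Let $y$ and $\mu$ be the classes of these sequences in a nonprincipal ultrapower of $\mathbb R$. Let $\mathcal O$ be its ring of finite elements.

Then (i) holds, and for $a\in S$,
$$\big|\,\mu\,(Xa)(y)-a(y)\log|a(y)|\,\big|\le C|a(y)|.$$
This gives (ii). For the fractions in (iii) it gives
$$\mu f'/f\in\log|f|+\mathcal O,\qquad \mu h'/h\in\log|h|+\mathcal O.$$
If $f$ is finite, so is $f\log|f|$, and hence so is $\mu f'$. If $h$ is infinitesimal, then $\mu h'/h$ is infinite. This proves (H1). If $f$ is positive and infinite, then $\mu f'/f>0$, which proves (H2).

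*Construction of the trajectory.* By the compactness theorem, all the axioms have a common model. Let $K=\mathbb R(y)$ be the subfield generated by $y$, with the induced order and valuation ring. By (ii), the derivation $X$ descends to $\mathbb R[y]$, and so it extends to $K$. It vanishes on $\mathbb R$ and satisfies $y'=X(y)$. By (iii), $K$ is a pre-$H$-field.

Embed $K$ in an $H$-closed field $\widehat K$, using (F1). The polynomial $X\rho$ has no terms of degree less than 2, so $\rho(y)'/\rho(y)\preccurlyeq1$. Applying (H1) in $\widehat K$ with $h=\rho(y)$ shows that $\widehat K$ has small derivation. The statement
$$\exists y\ \big(y'=X(y)\ \text{ and }\ 0\ne\rho(y)\prec1\big)$$
holds in $\widehat K$. By Lemma 2.1 it holds in $\mathbf H$. ∎

## 4. A linear estimate with uniform loss

For integers $q\ge0$ and $J\ge1$, let $\mathcal S_q(J)$ be the Banach space of sequences $(w_j)_{j\ge J}$, with values in $\mathbb C^d$ or $\mathbb C$, and with norm $\sup_j j^q|w_j|$.

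**Lemma 4.1.** *Let $B(t)$ be a bounded $d\times d$ matrix over $\mathbf H[\mathrm i]$. Let $M_j$ be the propagator of $z'=B(t)z$ from time $j$ to time $j+1$, and fix an integer $p\ge0$. For all large $J$ there is a linear operator*
$$\mathcal R:\mathcal S_{p+2d}(J)\to\mathcal S_p(J),$$
*with norm bounded independently of $J$, such that $w=\mathcal Rr$ solves $w_{j+1}-M_jw_j=r_j$.*

It is essential that the loss $2d$ does not depend on $B$.

*Proof.* Put $\mathbf K=\mathbf H[\mathrm i]$. The rule $\partial\cdot z=z'-Bz$ makes $\mathbf K^d$ a left module over the ring $\mathbf K[\partial]$ of differential operators. Each simple subquotient has the form $\mathbf K[\partial]/\mathbf K[\partial]\mathcal D$ with $\mathcal D$ monic and irreducible. By (F3), it has dimension one. So $\mathbf K^d$ has a full flag of submodules.

Since $\mathbf H$ is real closed, Gram–Schmidt gives a unitary matrix $U$ over $\mathbf K$ whose columns are adapted to this flag. The substitution $z=U\tilde z$ turns the equation into $\tilde z'=D\tilde z$, with $D$ upper triangular over $\mathbf K$. The new propagators
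$$T_j=U(j+1)^*M_jU(j)$$
are bounded and upper triangular, with diagonal entries $\exp\int_j^{j+1}D_{ll}\,dt$. Unitary substitutions preserve our norms, so it suffices to treat $T_j$.

Consider first the scalar equation $w_{j+1}=(T_j)_{ll}w_j+r_j$, with $r\in\mathcal S_{q+2}(J)$. For $u_j=j^qw_j$ it reads
$$u_{j+1}=\tau_ju_j+(j+1)^qr_j,\qquad|\tau_j|=\exp\int_j^{j+1}\Big(\operatorname{Re}D_{ll}+\frac qt\Big)dt.$$
The integrand lies in $\mathbf H$, so it has eventually constant sign. For large $J$ there are thus two cases. If $|\tau_j|\le1$ for all $j\ge J$, solve forward from $u_J=0$. Otherwise $|\tau_j|\ge1$ for all $j\ge J$, and we put
$$u_j=-\sum_{i\ge j}\frac{(i+1)^qr_i}{\tau_j\cdots\tau_i}.$$
In both cases
$$\sup_j|u_j|\le\sum_j(j+1)^q|r_j|\le2^{q+1}\|r\|_{\mathcal S_{q+2}}.$$

Now solve the triangular system in the order $l=d,d-1,\dots,1$, taking $q=p+2(l-1)$ for the $l$-th component. At each step the forcing term, which includes the components already found, lies in $\mathcal S_{q+2}(J)$. ∎

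## 5. Proofs of Theorem C and Corollary D

Let $F$ satisfy (1), with $i(F)\neq1$. If $DF(0)$ has an eigenvalue of modulus greater than 1, the strong unstable manifold contains an outgoing orbit. So assume it has no such eigenvalue.

Put $f=F^{-1}$ and $P=Df(0)$. Write $\mathbb R^d=E\oplus E'$, where $E$ is the generalized eigenspace of $P$ for the eigenvalue 1 and $E'$ is the invariant complement. All real eigenvalues of $P^{-1}|_{E'}$ are less than 1, so
$$\det(I-P^{-1}|_{E'})>0. \tag{4}$$
In particular $E\ne0$, since otherwise $i(F)=1$. Fix
$$p=2d+2,\qquad N=k(p+2d+1).$$

### Step 1. Polynomial approximation

We construct three objects:

- a polynomial map $\Phi(y)=y+h(y)$ on $E$, with $h:E\to E'$ and $h=O(|y|^2)$;
- a polynomial vector field $X$ on $E$, with $X(0)=0$ and nilpotent linear part $X_1$;
- a polynomial map $B$ from $E$ to the complex $d\times d$ matrices.

Let $\varphi^s$ be the flow of $X$. Let $M(y)$ be the propagator from time 0 to time 1 of $dz/ds=B(\varphi^sy)z$. We require
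$$f(\Phi(y))=\Phi(\varphi^1y)+O(|y|^{N+1}),\qquad Df(\Phi(y))=M(y)+O(|y|^{N+1}). \tag{5}$$

Start with the nilpotent logarithm $X_1$ of $P|_E$. Adding homogeneous terms $h_r,X_r$ of degree $r\ge2$ leaves the lower-order terms of $f\circ\Phi-\Phi\circ\varphi^1$ unchanged. It changes the term of degree $r$ by
$$\big(Ph_r(y)-h_r(e^{X_1}y)\big)-\int_0^1e^{(1-s)X_1}X_r(e^{sX_1}y)\,ds.$$
The first operator acts on $E'$-valued polynomials and has eigenvalues $\lambda-1\ne0$, where $\lambda\in\operatorname{spec}(P|_{E'})$. The integral operator acts on $E$-valued polynomials and is unipotent. Both are invertible, so the first relation in (5) can be achieved degree by degree.

Next choose a complex logarithm $B_0$ of $P$ whose eigenvalues have imaginary parts in $(-\pi,\pi]$. Adding a homogeneous term $B_r$ of degree $r\ge1$ changes $M(y)$ by
$$\int_0^1e^{(1-s)B_0}B_r(e^{sX_1}y)\,e^{sB_0}\,ds+O(|y|^{r+1}).$$
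The eigenvalues of this operator on $B_r$ are $\int_0^1e^{(1-s)\beta+s\beta'}ds$, with $\beta,\beta'\in\operatorname{spec}B_0$. They are nonzero because $\beta-\beta'\notin2\pi\mathrm i\mathbb Z\setminus\{0\}$. So the second relation in (5) can also be achieved degree by degree.

### Step 2. The index of $X$

Let $\widetilde F$ be the map $F$ in the coordinates $(y,z)\mapsto\Phi(y)+z$, where $z\in E'$. By (5),
$$\widetilde F(y,0)=(\varphi^{-1}y,0)+O(|y|^{N+1}).$$
Moreover $y-\varphi^{-1}y=W(y)X(y)$, where $W(y)=\int_{-1}^0D\varphi^s(y)\,ds$ and $W(0)$ is unipotent. Hence, as $(y,z)\to0$,
$$(y,z)-\widetilde F(y,z)=\big(W(y)X(y),\,(I-P^{-1})z\big)+O(|y|^{N+1})+o(|z|). \tag{6}$$
Setting $z=0$ and using (1) and $N\ge k$, we obtain
$$|X(y)|\ge c'|y|^k. \tag{7}$$
The main term of (6) therefore has norm at least $c''(|y|^k+|z|)$, and it dominates the errors. Homotopy invariance of the degree and (4) give $\operatorname{ind}X=i(F)\ne1$.

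By Proposition 3.1, $X$ has a nonzero trajectory $y(t)\to0$ whose coordinates lie in $\mathbf H$.

### Step 3. Decay exponents independent of $N$

We claim that, for large $t$,
$$t^{-d-1}\le|y(t)|\le Ct^{-1/k}. \tag{8}$$

Use orthonormal coordinates on $E$. Each $|y_i|$ is eventually monotone and tends to 0, so it is eventually nonincreasing. For $\lambda=\sum|y_i|$, (7) gives
$$-\lambda'=\sum|y_i'|\ge|X(y)|\ge c_1\lambda^{k+1}.$$
Thus $(\lambda^{-k})'\ge kc_1$, which proves the upper bound.

If the lower bound fails, then $|y(t)|\le t^{-d-1}$ for all large $t$, because both sides lie in $\mathbf H$. Each derivative $y^{(r)}$ is a polynomial in $y$ with no constant term and with linear part $X_1^ry$. So all derivatives tend to 0, and $X_1^d=0$ gives $|y^{(d)}|\le C|y|^2$. Integrating $d$ times from infinity yields
$$|y(t)|\le C\int_t^\infty s^{d-1}|y(s)|^2ds\le C|y(t)|\int_t^\infty s^{-2}ds=\frac Ct\,|y(t)|.$$
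This is impossible for large $t$, and (8) follows.

### Step 4. Shadowing

Put $a_j=\Phi(y(j))$ and $M_j=M(y(j))$. Then $M_j$ is the propagator of $z'=B(y(t))z$ from $j$ to $j+1$, so Lemma 4.1 provides an operator $\mathcal R$. Define
$$r_j=f(a_j)-a_{j+1},\qquad\Delta_j=Df(a_j)-M_j,$$
$$Q_j(u)=f(a_j+u)-f(a_j)-Df(a_j)u.$$
By (5), (8) and the choice of $N$, both $r_j$ and $\Delta_j$ are $O(j^{-p-2d-1})$. Also $Q_j(0)=0$, and $Q_j$ has Lipschitz constant $O(j^{-p})$ on $|u|\le j^{-p}$.

Consider the map
$$\mathcal Q(w)_j=r_j+\Delta_jw_j+Q_j(\operatorname{Re}w_j)$$
from the closed unit ball of $\mathcal S_p(J)$ to $\mathcal S_{p+2d}(J)$. Since $p=2d+2$, its supremum norm and its Lipschitz constant are both $O(1/J)$. For large $J$, the map $\mathcal R\mathcal Q$ is therefore a contraction of that ball. Its fixed point satisfies
$$w_{j+1}=Df(a_j)w_j+r_j+Q_j(\operatorname{Re}w_j).$$

Taking real parts shows that $x_j=a_j+\operatorname{Re}w_j$ satisfies $x_{j+1}=f(x_j)$. Clearly $x_j\to0$. By (8),
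$$|x_j|\ge\tfrac12j^{-d-1}-j^{-p}>0$$
for large $j$. So $(x_j)$ is an outgoing orbit of $F$, and Theorem C is proved. ∎

*Proof of Corollary D.* Let $\varphi^t$ be the flow of $X$. We have
$$x-\varphi^{\tau}(x)=-\Big(\int_0^\tau D\varphi^s(x)\,ds\Big)X(x).$$
So for small $\tau>0$ the maps $\varphi^{\pm\tau}$ have finite type, with $i(\varphi^\tau)=(-1)^d\operatorname{ind}X$ and $i(\varphi^{-\tau})=\operatorname{ind}X$. Theorem C gives part 1.

For part 2, suppose $0$ is stable. Then no nonconstant trajectory tends to $0$ in the past. By part 1, some $x_0\ne0$ tends to $0$ in the future. Stability gives a small open forward-invariant neighbourhood $U$ of $0$ with $x_0\notin\overline U$. For $t\geq0$, the set $\varphi^t(U)\subset U$ has the same finite measure as $U$, so it is dense in $U$. Hence $\varphi^t(\overline U)=\overline U$. Since $\varphi^t(x_0)\in U$ for large $t$, injectivity of the flow gives $x_0\in\overline U$, a contradiction. ∎

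## 6. Closed geodesics

### 6.1. The reduced function

Let $\gamma$ be non-lightlike. Use Fermi coordinates $(t,q)\mapsto\exp_{\gamma(t)}\sum q_i\nu_i(t)$, in which $(t+T,q)$ and $(t,Aq)$ represent the same point. Nearby geodesics, parametrized by $t$, are the extremals of
$$L(t,q,v)=e\sqrt{e\,g_{(t,q)}\big((1,v),(1,v)\big)}.$$
The standard expansion of the metric in these coordinates gives
$$L=e+\tfrac12\langle Gv,v\rangle+\tfrac12\langle R(t)q,q\rangle+O(|(q,v)|^3).$$
Also $L(t+T,q,v)=L(t,Aq,Av)$.

The Euler–Lagrange operator $\mathcal E(q)=L_q-\frac d{dt}L_v$ is a smooth map from a neighbourhood of $0$ in $\mathcal W$ to $L^2$, with derivative $\mathcal A$ at $0$. The Poincaré map is
$$F(q(0),\dot q(0))=(Aq(T),A\dot q(T)),\qquad\text{where }\mathcal E(q)=0.$$
It satisfies $\det DF(0)=1$, and it is analytic if $g$ is.

Let $\Pi$ be the $L^2$-orthogonal projection onto $\mathcal N=\ker\mathcal A$. By the implicit function theorem, each small $\xi\in\mathcal N$ determines a unique small $q_\xi\in\mathcal W$ with $\Pi q_\xi=\xi$ and $\mathcal E(q_\xi)\in\mathcal N$. Define
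$$\psi(\xi)=\int_0^TL(t,q_\xi,\dot q_\xi)\,dt.$$
Integration by parts gives $\nabla\psi(\xi)=\mathcal E(q_\xi)$. So small critical points of $\psi$ correspond to small fixed points of $F$, and $\delta(\gamma)$ is defined whenever $\gamma$ is isolated.

### 6.2. The index formula

The linear part of the next proof is the parity computation that underlies [BT, HS, HPY].

**Proposition 6.1.** *If $\gamma$ is isolated and not lightlike, then $i(F)=\sigma(\gamma)\delta(\gamma)$.*

*Proof.* **Reduction to the kernel.** For small $(z,\eta)\in\mathbb R^{2n}\times\mathcal N$, let $q$ solve the differential equation $\mathcal E(q)=\eta$ with $(q(0),\dot q(0))=z$. Put
$$b(z,\eta)=z-(Aq(T),A\dot q(T)),\qquad\Theta(z,\eta)=(b,\eta),\qquad\Psi(z,\eta)=(b,\Pi q).$$

A vector in $\ker D\Psi(0)$ corresponds to some $u\in\mathcal W$ with $\mathcal Au\in\mathcal N$ and $\Pi u=0$. Self-adjointness gives $\mathcal Au=0$, and then $u=0$. So $\Psi$ is a local diffeomorphism.

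The homotopy $(b(z,\tau\eta),\eta)$, $0\le\tau\le1$, shows that $\deg\Theta=i(F)$. On the other hand,
$$\Theta\Psi^{-1}(a,\xi)=(a,\eta(a,\xi)),\qquad\eta(0,\xi)=\nabla\psi(\xi).$$
The homotopy $(a,\eta(\tau a,\xi))$ shows that this map has degree $\delta(\gamma)$. Thus
$$i(F)=\operatorname{sign}\det D\Psi(0)\cdot\delta(\gamma). \tag{9}$$

**Linear families.** Let $\mathcal A^\tau=\mathcal A^0+\tau V$ be a family of operators of the same form as $\mathcal A$, with $V$ a symmetric matrix. Let $P^\tau$ be their Poincaré matrices. Repeat the construction above with $\mathcal A^\tau$ in place of $\mathcal E$, using the fixed space $\mathcal N^0=\ker\mathcal A^0$ and its projection $\Pi^0$.

The resulting maps $\Theta^\tau,\Psi^\tau$ are linear, and $\det\Theta^\tau=\det(I-P^\tau)$. Since $\Pi^0\mathcal A^0=0$,
$$\eta(0,\xi)=\Pi^0\mathcal A^\tau q_\xi=\tau\Gamma\xi+O(\tau^2),\qquad\Gamma=\Pi^0V|_{\mathcal N^0}.$$
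Taking determinants gives
$$\det(I-P^\tau)=\tau^{\dim\mathcal N^0}\big(\det\Psi^0\,\det\Gamma+O(\tau)\big). \tag{10}$$

Let $P_{\varepsilon,s}$ be the Poincaré matrix of $\mathcal A+\varepsilon I+sG$. Taking $\mathcal A^0=\mathcal A$ and $V=I$ in (10), we get, for small $\varepsilon>0$,
$$\operatorname{sign}\det D\Psi(0)=\operatorname{sign}\det(I-P_{\varepsilon,0}). \tag{11}$$

**Large $s$.** Write $s=\kappa^2$. For $\theta,\varepsilon\in[0,1]$, suppose $u\in\mathcal W$ solves
$$\ddot u=\kappa^2u+\theta G(R+\varepsilon I)u.$$
Put $u_\pm=u\pm\dot u/\kappa$ and $m=\sup(|u_+|+|u_-|)$. Then $\dot u_\pm=\pm\kappa u_\pm+O(m/\kappa)$, so
$$u_+(t)=e^{-\kappa(T-t)}u_+(T)+O(m/\kappa^2),\qquad u_-(t)=e^{-\kappa t}u_-(0)+O(m/\kappa^2).$$
Thus $u_+(0)$ and $u_-(T)$ are $o(1)m$ as $\kappa\to\infty$. By the boundary conditions, so are $u_+(T)$ and $u_-(0)$. Hence $m=o(1)m$, and $u=0$ for large $\kappa$, uniformly in $\theta$ and $\varepsilon$.

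We may therefore compute the sign of $\det(I-P_{\varepsilon,s})$ at $\theta=0$. There the Poincaré matrix is conjugate to $e^{\kappa T}A\oplus e^{-\kappa T}A$. For large $s_0$ this gives
$$\operatorname{sign}\det(I-P_{\varepsilon,s_0})=(-1)^n\det A. \tag{12}$$

**Counting crossings.** For small $\varepsilon>0$, the path $\mathcal A+\varepsilon I+sG$, $0\le s\le s_0$, has invertible endpoints. Its spectral flow is still $\iota(\gamma)$, because zero eigenvalues are counted as positive.

For almost every such $\varepsilon$, all crossings are regular: the operator $\Gamma$ associated with $V=G$ is invertible at each crossing. The spectral flow is then the sum of the signatures of these operators ([RS]; see also [HPY, Appendix A.2]). So $\iota(\gamma)$ is congruent modulo 2 to the sum of the kernel dimensions. By (10),
$$\operatorname{sign}\det(I-P_{\varepsilon,0})=(-1)^{\iota(\gamma)}\operatorname{sign}\det(I-P_{\varepsilon,s_0}).$$
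Together with (9), (11) and (12), this proves the proposition. ∎

### 6.3. Proofs of Theorem A and Corollary B

For any germ $F$ on $\mathbb R^d$ with an isolated fixed point, $\mathrm{id}-F^{-1}=-(\mathrm{id}-F)\circ F^{-1}$. Hence
$$i(F^{-1})=(-1)^d\operatorname{sign}\det DF(0)\cdot i(F). \tag{13}$$

*Theorem A, part 1.* Here $d=2n$ and $\det DF(0)=1$. By Proposition 6.1 and (13),
$$i(F^{-1})=i(F)=\sigma(\gamma)\delta(\gamma)\ne1.$$
Apply Theorem C to $F$ and to $F^{-1}$.

*Theorem A, part 2.* The bundle of null rays is the regular level set $\{g(v,v)=0\}$ in the unit sphere bundle of an auxiliary Riemannian metric. The total space of a unit tangent bundle is orientable, so this level set is an orientable manifold of dimension $2n$.

Lightlike geodesics define a nonsingular oriented line field on it. The Poincaré map of $\gamma$ therefore preserves orientation and acts in the odd dimension $2n-1$. By (13), $i(F^{-1})=-i(F)$. At least one of these indices differs from 1, and Theorem C applies. ∎

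*Corollary B.* In both cases $G=I$, and $q=0$ locally minimizes $\int L\,dt$. So $\mathcal A\ge0$ and $\iota(\gamma)=0$. The function $\psi$ has a local minimum at its isolated critical point $0$. The gradient has degree 1 at such a point [Am], so $\delta(\gamma)=1$. The hypotheses now give $\sigma(\gamma)\delta(\gamma)=(-1)^n\det A=-1$, and Theorem A applies. ∎

## 7. Two examples

**Example 7.1 (the exception $\delta=-1$ is necessary).** On $(\mathbb R/\mathbb Z)\times(-1,1)$ take
$$g=(1-q^4)^2dt^2+dq^2,\qquad\gamma=\{q=0\}.$$
Here $n=1$, $A=1$, $R=0$ and $\iota(\gamma)=0$. So $\sigma(\gamma)=-1$ and $\gamma$ is linearly unstable.

The kernel consists of the constants, $q_\xi\equiv\xi$, and $\psi(\xi)=1-\xi^4$. Thus $\gamma$ is isolated and $\delta(\gamma)=-1$. Let $\theta$ be the angle with $\partial_t$. Clairaut's integral $(1-q^4)\cos\theta$ attains its maximum on the unit tangent bundle exactly along $\dot\gamma$. Hence $\gamma$ is Lyapunov stable.

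**Example 7.2 (a stable minimizer on a smooth orientable 4-manifold).** We use magnetic confinement by nested tori, in the spirit of the smooth counterexamples in [KT1, BV].

Let $D\subset\mathbb R^3$ be a solid torus of revolution with $0$ in its interior. Let $(r,\vartheta)$ be polar coordinates about its axis. Choose a compact rotation-invariant neighbourhood $Z$ of $\partial D$ that misses $0$ and the axis. Choose a smooth rotation-invariant function $\chi$, supported in the interior of $Z$, with $\chi=1$ on $\partial D$.

Take $\lambda>0$ so small that the sets $\lambda^jZ$, $j\ge0$, are disjoint. Denote the correspondingly rescaled objects by $r_j,\vartheta_j,\chi_j$. If $c_j>0$ tends to zero fast enough, then $\alpha=\sum c_j\chi_j\,d\vartheta_j$ is a smooth 1-form that is flat at $0$. On $(\mathbb R/\mathbb Z)\times\mathbb R^3$ put
$$g=(dt+\alpha)^2+|dq|^2,\qquad\gamma=\{q=0\}.$$

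*The geodesic $\gamma$ is a local minimizer.* A closed curve $t\mapsto(t,q(t))$ that is $C^1$-close to $\gamma$ has length at least
$$1+\oint_q\alpha+\tfrac14\int_0^1|\dot q|^2dt.$$
By Stokes' theorem, $|\oint_q\alpha|\le\sup|d\alpha|\,\big(\int_0^1|\dot q|\,dt\big)^2$, where the supremum is over a small ball about $0$. Since $d\alpha(0)=0$, the length is at least 1.

*The geodesic $\gamma$ is Lyapunov stable.* Along a unit speed geodesic, $\kappa=\dot t+\alpha(\dot q)$ and $|\dot q|$ are constant. While $q\in\lambda^jZ$, rotational symmetry also conserves
$$r_j^2\dot\vartheta_j+\kappa c_j\chi_j.$$
To leave $\lambda^jD$, a geodesic starting near $q=0$ must pass within $\lambda^jZ$ from $\chi_j=0$ to $\chi_j=1$. This requires
$$|\kappa|c_j\le2|\dot q|\max_{\lambda^jZ}r_j.$$
For fixed $j$, this fails when the initial vector is close enough to $\dot\gamma$, since then $\kappa$ is near 1 and $|\dot q|$ is near 0. The sets $\lambda^jD$ shrink to $0$, so $\gamma$ is stable.

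In Example 7.2 the metric is not analytic and $\gamma$ is not isolated. This paper does not decide whether Corollary B extends to non-isolated minimizers of analytic metrics, or to all isolated minimizers of smooth metrics.
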